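# Nonuniqueness from smooth data for the relativistic Vlasov–Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that finite-energy weak solutions of the three-dimensional relativistic Vlasov–Maxwell system are not unique and need not conserve entropy. Every nontrivial classical solution with compactly supported particle density shares its initial datum with infinitely many nonnegative weak solutions. These solutions have integrable Lorentz force and conserve charge, momentum and energy locally. Their entropy can either increase or decrease. The result follows from an h-principle: the collisionless system can imitate a smooth collision term that respects the five local conservation laws.

## 1. Introduction

### 1.1 The problem

Write $z=(t,x)\in\mathbb R^{1+3}$. For a momentum $\xi\in\mathbb R^3$ put $\xi^0=\sqrt{1+|\xi|^2}$ and $v=\xi/\xi^0$. Let $D=\partial_t+v\cdot\nabla_x$, $F=(E,B)$ and $K_F=E+v\times B$. The relativistic Vlasov–Maxwell system is

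$$
\begin{gathered}
Df+\operatorname{div}_\xi(K_Ff)=0,\\
\partial_tE=\nabla\times B-j,\quad \partial_tB=-\nabla\times E,\quad \operatorname{div}E=\rho,\quad \operatorname{div}B=0 .
\end{gathered}\tag{1}
$$

Here $(\rho,j)=J[f]$. With Greek indices running from $0$ to $3$, and repeated indices summed,

$$
J^\mu[f]=\int\frac{\xi^\mu}{\xi^0}f\,d\xi,\qquad \Sigma^{\mu\nu}[f]=\int\frac{\xi^\mu\xi^\nu}{\xi^0}f\,d\xi .
$$

A *weak solution* on $[0,T]$ is a distributional solution of (1) such that $f$ has compact support and

$$
0\le f\in C([0,T];L^1),\qquad F\in C([0,T];L^2),\qquad |F|f\in L^1([0,T]\times\mathbb R^6).
$$

We call it *classical* if it is smooth and $F$ is bounded. It is *renormalized* if $\beta(f)$ solves the Vlasov equation with the same field for every bounded $\beta\in C^1$.

Let $\Theta^{\mu\nu}[F]$ be the Maxwell energy–momentum tensor, so that $\Theta^{00}=|F|^2/2$. The local conservation laws are

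$$
\partial_\mu J^\mu[f]=0,\qquad \partial_\mu\big(\Sigma^{\mu\nu}[f]+\Theta^{\mu\nu}[F]\big)=0. \tag{2}
$$

Classical solutions satisfy (2) and conserve $\mathcal H(f)=\iint f\log f\,dx\,d\xi$.

We address two questions. Is a finite-energy weak solution determined by its initial datum? Must it be renormalized and conserve $\mathcal H$?

### 1.2 Previous results

Compatible data with $0\le f_0\in C_c^\infty$ and $F_0\in\bigcap_sH^s$ have a classical solution for some $T>0$; see [9]. The recent preprint [18] obtains every $T$. We do not use that result.

Global weak solutions are due to DiPerna and Lions [6]. We use the version of Rein [19], as stated in [1, Theorem 1].

**Theorem A.** *Let $0\le f_0\in L^\infty$ with $\xi^0f_0\in L^1$, and let $F_0\in L^2$ satisfy the divergence constraints. Then (1) has a global distributional solution with these data, weakly continuous in $L^2$, with $f\ge0$. Its charge is constant. Its energy and the $L^p$ norms of $f$, $1\le p\le\infty$, are at most their initial values.*

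Rein [19] records that uniqueness is not known. Cheverry and Ibrahim [4] prove local uniqueness in a more regular class. Eyink [7] studied anomalous entropy production and derived necessary conditions for it. Bardos, Besse and Nguyen [1] proved renormalization and entropy conservation under fractional Sobolev regularity; see [17] for an endpoint case. To my knowledge, no example of nonuniqueness or of entropy nonconservation was known for (1) in any class of nonnegative finite-energy solutions.

The closest nonuniqueness result is that of Huang, Wu and Xiong [10] for the three-dimensional Vlasov–Poisson system. They construct a special datum with unbounded velocity support that has two bounded Lagrangian solutions. Those solutions are renormalized. Earlier Vlasov–Poisson examples are one-dimensional, and either measure-valued [14] or forced [11]. Convex integration has been applied to the stationary isotropic Landau equation [8], and to the Vlasov–Navier–Stokes system [12], where the nonuniqueness comes from the fluid.

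### 1.3 New results

Fix $1<p<9/8$ and $1<q<3/2$.

**Theorem 1.** *Let $(\bar f,\bar F)$ be a classical solution on $[0,T]$ with $\bar f\not\equiv0$, and let $\delta>0$. There are infinitely many weak solutions $(f,F)$ with the same initial datum and the following properties.*

1. *$f\in C([0,T];L^p)$, $\rho,j\in C([0,T];L^q)$, and $f(T)$ is continuous.*
2. *The laws (2) hold. Total charge, momentum and energy are constant.*
3. *$(f,F)=(\bar f,\bar F)$ for $z$ outside a subset of $(0,T]\times\mathbb R^3$ of diameter less than $\delta$.*
4. *$\mathcal H(f(T))\neq\mathcal H(f(0))$, and $f$ is not renormalized. Each sign of the entropy change occurs for infinitely many of the solutions.*

*Each solution extends to a global distributional solution with constant charge and with energy at most the initial energy.*

Theorem 1 follows from an h-principle. Fix an open ball $V\subset\mathbb R^3_\xi$. Fix also a bounded, relatively open set $\Omega\subset(0,T]\times\mathbb R^3$ that contains the causal future of each of its points up to time $T$. Put $\Omega^\circ=\Omega\cap\{t<T\}$.

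**Definition.** A *subsolution* is a smooth pair $(f,F)$ on $[0,T]$ with the following properties.

* $f\ge0$ has compact support, vanishes for $\xi\notin V$, and is strictly positive on $\Omega\times V$.
* $F\in C([0,T];L^2)$ solves Maxwell's equations with current $J[f]$.
* The *defect* $Q=Df+\operatorname{div}_\xi(K_Ff)$ vanishes for $z\notin\Omega$, and $\int(1,\xi,\xi^0)\,Q\,d\xi=0$ for every $z$.

The *distance* between two pairs is

$$
\sup_{t\le T}\Big(\|f-f'\|_{L^p_{x,\xi}}+\|f-f'\|_{L^q_xL^1_\xi}+\|F-F'\|_{L^2_x}\Big)+\|f(T)-f'(T)\|_{L^\infty}.
$$

**Theorem 2.** *Every subsolution is a limit, in this distance, of weak solutions that satisfy (2), are supported in $\{\xi\in\overline V\}$, and agree with the subsolution for $z\notin\Omega$.*

**Scope.** The solutions of Theorem 1 are not in the class of Theorem A, and we claim no $L^2$ bound on $f$. For smooth data this restriction is necessary, because weak–strong uniqueness holds in that class (Section 6). Uniqueness in the class of Theorem A for rough data is not decided here. We do not claim that $9/8$ and $3/2$ are optimal.

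### 1.4 Method

We use convex integration [5, 3, 16, 2], with the positivity mechanism of Lü and Röckner [13]. For Fokker–Planck equations on $\mathbb R^d$, they add concentrated nonnegative blocks and subtract their small means. They remove the remaining nonlocal error by solving a linear equation. The resulting signed corrector is dominated pointwise by a positive solution of the free equation, in their case the heat flow.

We use the same design, with a multiscale solution of $Df=0$ as the dominating solution. In [13] the drift can be chosen freely, whereas here the particles must generate it. This leads to three further ingredients.

* The blocks are beams that focus at a spacetime point and scatter in their own field. Such events generate all conservative defects (Section 3).
* Each event radiates. Placing the events at random makes the total radiation small (Section 4.2).
* A corrector carrying no current restores local energy–momentum conservation. This is the signed corrector that must be dominated (Section 4.3).

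## 2. Preliminaries

**Moments.** Put $F\diamond J=(E\cdot j,\ \rho E+j\times B)$. For smooth $f$ with bounded momentum support, $Q=Df+\operatorname{div}_\xi(K_Ff)$ satisfies

$$
\int Q\,d\xi=\partial_\mu J^\mu[f],\qquad \int\xi^\nu Q\,d\xi=\partial_\mu\Sigma^{\mu\nu}[f]-(F\diamond J[f])^\nu . \tag{3}
$$

Smooth Maxwell fields satisfy $\partial_\mu\Theta^{\mu\nu}=-(F\diamond J)^\nu$. Hence subsolutions satisfy (2).

The fourteen functions $\xi^\mu/\xi^0$ and $\xi^\mu\xi^\nu/\xi^0$, $\mu\le\nu$, are linearly independent on every open set. To see this, extend a relation by analyticity, multiply by $\xi^0$, and use that $\xi^0$ is not a rational function. We can therefore fix $\psi_\mu,\psi_{\mu\nu}\in C_c^\infty(V)$ such that, for all vectors $Y$ and symmetric matrices $M$,

$$
J[Y\psi]=Y,\qquad J[M\psi]=0,\qquad \Sigma[M\psi]=M. \tag{4}
$$

Here $Y\psi=Y^\mu\psi_\mu$ and $M\psi=M^{\mu\nu}\psi_{\mu\nu}$.

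**Norms.** For $h\in L^1(V)$ and $0<\alpha\le1$ set

$$
|h|_{-\alpha}=\sup\Big\{\int h\phi:\ \|\phi\|_{C^{0,\alpha}(\overline V)}\le1\Big\},\qquad \|Q\|_{-\alpha}=\int|Q(z,\cdot)|_{-\alpha}\,dz .
$$

Extending $\phi$ and mollifying it at scale $s\le1$ gives

$$
|h|_{-\alpha}\le C\big(s^\alpha\|h\|_{L^1}+s^{\alpha-1}|h|_{-1}\big),\qquad |h|_{-1}\le C\big(s\|h\|_{L^1}+s^{-1}\|h\|_{H^{-2}(\mathbb R^3)}\big). \tag{5}
$$

**Retarded fields.** Let

$$\Box^{-1}h(z)=\int h(t-|y|,x-y)\,\frac{dy}{4\pi|y|}.$$

A four-vector $J$ has potential $A=(A^0,\mathbf A)=\Box^{-1}J$ and field $(-\nabla A^0-\partial_t\mathbf A,\ \nabla\times\mathbf A)$. This field solves Maxwell's equations if $\partial_\mu J^\mu=0$. We write $F[h]$ for the field of $J[h]$. Put $d(z)=\big|t-|x|\big|$ and $\langle s\rangle=1+|s|$.

**Lemma 3.** *For $\sigma,\tau>0$ and $l\ge1$,*

$$
\Box^{-1}(\sigma+|\cdot|)^{-3-l}\le \frac{C}{(\sigma+|z|)(\sigma+d(z))^{l}},\qquad
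\Box^{-1}\frac{\mathbf 1_{|\cdot|\le\tau}}{(\sigma+|\cdot|)^{3}}\le \frac{C\log(2+\tau/\sigma)}{\sigma+|z|}\mathbf 1_{d(z)\le2\tau}.
$$

*Proof.* The formula for $\Box^{-1}$ gives $\Box^{-1}\mathbf 1_{|\cdot|\le s}\le Cs^3(s+|z|)^{-1}\mathbf 1_{d(z)\le2s}$. Sum over dyadic $s\ge\sigma$. The support assertion is the case $s=\tau$. ∎

**Lemma 4.** *Let $H(s,y,\xi)$ be smooth and supported in a fixed compact set in $(y,\xi)$. Assume $|\partial_s^k\nabla_{y,\xi}^lH|\le C_{kl}\langle s\rangle^{-k}$ for all $k,l$. Then $h=\sigma^{-3}H(t/\sigma,(x-vt)/\sigma,\xi)$ satisfies*

$$
\int|h|\,d\xi\le C(\sigma+|z|)^{-3},\qquad |\partial_z^lJ[h]|\le C_l(\sigma+|z|)^{-3-l}.
$$

*Proof.* By scaling take $\sigma=1$. On the support, $|x|\le C+|t|$, so only $|t|\ge1$ needs attention. The substitution $\xi\mapsto y=x-vt$ gives

$$J[h]=|t|^{-3}\int\widetilde H\big(t,y,(x-y)/t\big)\,dy,$$

where $\widetilde H$ obeys the same bounds as $H$. Each derivative in $z$ gains a factor $|t|^{-1}$. The same substitution bounds $\int|h|\,d\xi$. ∎

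## 3. Focusing beams generate all conservative defects

A *profile* is a real function $G\in C_c^\infty(\mathbb R^3\times V)$. Its *beam* is $g=G(x-vt,\xi)$, which solves $Dg=0$. By the classical formula for a uniformly moving charge, the potential of $g$ is

$$
\iint(1,v)\,\Phi_v(x-vt-y)\,G(y,\xi)\,dy\,d\xi,\qquad \Phi_v(x)=\frac{1}{4\pi\sqrt{(1-|v|^2)|x|^2+(v\cdot x)^2}}. \tag{6}
$$

The Fourier transform of $\Phi_v$ is $(|k|^2-(k\cdot v)^2)^{-1}$.

Let $\bar\rho=\int|g|\,d\xi$. By (6), $|F[g]|\le C_V\,\bar\rho*_x|x|^{-2}$. Put $v_*=\sup_V|v|<1$. This bound and Lemmas 3 and 4 give

$$
|F[g]|\le C\langle z\rangle^{-2}\ \text{ everywhere},\qquad |\partial^lF[g]|\le C_l\langle t\rangle^{-2-l}\ \text{ for }|x|\le C+v_*|t|. \tag{7}
$$

Define the *cost* $[G]$ and the *collision term* $\mathcal Q(G)$ by

$$
[G]^2=\int_{\mathbb R}\iint\frac{\bar\rho(t,x)\bar\rho(t,x')}{|x-x'|^2}\,dx\,dx'\,dt,\qquad
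\mathcal Q(G)=\operatorname{div}_\xi\bar S,\quad \bar S=\int_{\mathbb R^4}K_{F[g]}\,g\,dz .
$$

The cost is finite and monotone in $|G|$. It satisfies the triangle inequality because the kernel $|x|^{-2}$ is positive definite. Moreover,

$$
\|F[g]\,g\|_{L^1}\le C_V[G]^2. \tag{8}
$$

By (7), $\mathcal Q(G)\in C_c^\infty(V)$. It has two further properties.

* It annihilates $\mathcal I=\operatorname{span}\{1,\xi^0,\xi^1,\xi^2,\xi^3\}$. Indeed, $\int\xi^\nu\mathcal Q(G)\,d\xi=-\int(F[g]\diamond J[g])^\nu dz$ is the change of $\int\Theta^{0\nu}dx$ between $t=-\infty$ and $t=+\infty$. This is zero by (7).
* Replacing $G(y,\xi)$ by $G(-y,\xi)$ preserves the cost and reverses the sign of $\mathcal Q(G)$. Indeed, by (6), it replaces $g(z)$ by $g(-z)$ and $F[g](z)$ by $-F[g](-z)$.

**Proposition 5.** *Let $0<\alpha<1$. There is $C_*=C_*(V,\alpha)$ with the following property. If $h\in L^1(V)$ annihilates $\mathcal I$ and $\delta>0$, there are finitely many profiles $G_l\ge0$ and numbers $c_l\ge0$ such that*

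$$
[G_l]\le1,\qquad \sum c_l\le C_*|h|_{-\alpha},\qquad \Big|h+\sum c_l\mathcal Q(G_l)\Big|_{-\alpha}\le\delta .
$$

*Proof.* For $\phi\in C(\overline V)$ put

$$\mathcal N(\phi)=\sup\{\langle\mathcal Q(G),\phi\rangle:\ G\ge0,\ [G]\le1\}\in[0,\infty].$$

By the two properties above, $\mathcal N$ is a lower semicontinuous extended seminorm that vanishes on $\mathcal I$. We will prove

$$
\inf_{\phi_0\in\mathcal I}\|\phi-\phi_0\|_{C^{0,\alpha}}\le C_*\mathcal N(\phi). \tag{9}
$$

Derivatives of $\phi$ below are distributional.

*Step 1: polarization.* The form $\mathcal B(G,G')=\mathcal Q(G+G')-\mathcal Q(G)-\mathcal Q(G')$ is bilinear. For nonnegative profiles, normalization gives $|\langle\mathcal B(G,G'),\phi\rangle|\le6\mathcal N(\phi)[G][G']$.

A signed $G$ is the difference of the nonnegative profiles $\frac12(\chi\sqrt{G^2+s^2}\pm G)\le|G|+s\chi$, where $\chi$ is a cutoff equal to $1$ on $\operatorname{supp}G$. Letting $s\downarrow0$, we obtain for all profiles

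$$
|\langle\mathcal B(G,G'),\phi\rangle|\le24\,\mathcal N(\phi)[G][G']. \tag{10}
$$

*Step 2: momentum exchange.* Suppose $G$ and $G'$ have disjoint momentum supports. We have $K_F=-\nabla_x(A^0-v\cdot\mathbf A)-D\mathbf A$, and the last term integrates to zero against a beam. Thus (6) gives $\int K_{F[g']}g\,dz=\int\kappa(\xi,\xi')\,d\xi'$, where

$$
\begin{aligned}
\kappa&=-(1-v\cdot v')\iint G(y,\xi)\,\nabla\big(\Phi_{v'}*G'(\cdot,\xi')\big)\big(y+(v-v')t\big)\,dy\,dt\\
&=-\frac{1-v\cdot v'}{4\pi^2|v-v'|}\int_{k\perp v-v'}\frac{\mathrm i k\,\overline{\hat G(k,\xi)}\,\hat G'(k,\xi')}{|k|^2-(k\cdot v)^2}\,dk .
\end{aligned}
$$

The second line is Fourier inversion in the direction $v-v'$. It is justified because the integral in $y$ is $O(\langle t\rangle^{-2})$, and the integrals over parallel planes in $k$ depend continuously and integrably on the plane.

On the plane of integration, $k\cdot v=k\cdot v'$. The substitution $k\mapsto-k$ therefore shows that exchanging the two beams reverses the sign of $\kappa$. Hence

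$$
\langle\mathcal B(G,G'),\phi\rangle=-\iint\kappa(\xi,\xi')\cdot\big(\nabla\phi(\xi)-\nabla\phi(\xi')\big)\,d\xi\,d\xi'. \tag{11}
$$

Fix $\beta\in C_c^\infty(\mathbb R^3)$ with integral $1$. For $y\in\mathbb R^3$ and $\xi\ne\xi'$ define

$$
\mathsf A_y(\xi,\xi')=\frac{1-v\cdot v'}{4\pi^2|v-v'|}\int_{k\perp v-v'}\frac{k\otimes k\,|\hat\beta(k)|^2\cos(k\cdot y)}{|k|^2-(k\cdot v)^2}\,dk .
$$

This matrix is smooth in $(y,\xi,\xi')$. The matrix $\mathsf A_0$ is nonnegative with kernel $\mathbb R(v-v')$, like the kernel of the Landau collision operator. Consequently, if $0\le\omega\in C_c^\infty(V)$ is nonzero, then $\int\mathsf A_0(\xi,\xi')\omega(\xi')\,d\xi'$ is positive definite for $\xi\notin\operatorname{supp}\omega$.

*Step 3: a Hölder estimate.* Fix two such bumps with disjoint supports. For $\xi_1\in\overline V$, let $\omega$ be the one whose support is farther from $\xi_1$, and put $v_1=v(\xi_1)$. Let $c_0>0$ be a small constant, let $0<\lambda\le c_0$, and put $\Lambda=c_0/\lambda$. On $U=B_\lambda(\xi_1)\cap V$ define

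$$
\bar{\mathsf A}(\xi,\xi')=\frac1\Lambda\int_0^\Lambda\mathsf A_{s(v-v_1)}(\xi,\xi')\,ds,\qquad \mathsf M(\xi)=\int\bar{\mathsf A}(\xi,\xi')\omega(\xi')\,d\xi' .
$$

Since $|s(v-v_1)|\le c_0$, the matrix $\mathsf M$ is uniformly positive definite when $c_0$ is small.

Let $X\in C_c^\infty(U;\mathbb R^3)$ with $|X|\le1$, and put $Z=\mathsf M^{-1}X$. For $l=1,2,3$ take

$$
G_l(y,\xi)=\beta(y)Z_l(\xi),\qquad G'_l(y,\xi')=\frac{\omega(\xi')}\Lambda\int_0^\Lambda\partial_l\beta\big(y+s(v'-v_1)\big)\,ds .
$$

The first beam stays focused for a time of order $\Lambda$. The second is an average of beams that focus at the points $s(1,v_1)$ along its path. The sum over $l$ of the corresponding kernels $\kappa$ is $\bar{\mathsf A}(\xi,\xi')Z(\xi)\omega(\xi')$. By (11),

$$
\sum_l\langle\mathcal B(G_l,G_l'),\phi\rangle=\int\phi\operatorname{div}X-\int\phi\operatorname{div}X',
$$

where $X'(\xi')=\omega(\xi')\int\bar{\mathsf A}Z\,d\xi$ satisfies $\|X'\|_{C^1}\le C\lambda^3$.

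To estimate the costs we use $\|\bar\rho*|x|^{-2}\|_\infty\le C\|\bar\rho\|_1^{1/3}\|\bar\rho\|_\infty^{2/3}$. The first beam has mass at most $C\lambda^3$ and density at most $C\lambda^3\langle\lambda t\rangle^{-3}$. Hence $[G_l]^2\le C\lambda^5$.

The constituent of the second beam with parameter $s$ has bounded mass and density at most $C\langle t-s\rangle^{-3}$. Hence

$$
[G'_l]^2\le\frac C{\Lambda^2}\int_0^\Lambda\!\!\int_0^\Lambda\!\!\int_{\mathbb R}\min\big(\langle t-s\rangle^{-2},\langle t-s'\rangle^{-2}\big)\,dt\,ds\,ds'\le\frac{C\log(2+\Lambda)}{\Lambda}.
$$

Apply (10) and take the supremum over $X$. The total variation of $\phi$ on $U$ is then at most

$$C\lambda^3\sqrt{\log(2+1/\lambda)}\,\big(\mathcal N(\phi)+\|\phi\|_\infty\big).$$

The set $U$ is convex and has volume comparable to $\lambda^3$. By Poincaré's inequality, the mean oscillation of $\phi$ on $U$ is at most $C_\alpha\lambda^\alpha(\mathcal N(\phi)+\|\phi\|_\infty)$. Campanato's characterization of Hölder spaces gives

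$$
\|\phi\|_{C^{0,\alpha}(\overline V)}\le C\big(\mathcal N(\phi)+\|\phi\|_\infty\big). \tag{12}
$$

*Step 4: the null space.* Suppose $\mathcal N(\phi)=0$. Apply (10) and (11) to the profiles $\beta Z_l$ and $(\partial_l\beta)\,\omega$, where now $Z$ and $\omega$ are arbitrary with disjoint supports. This gives

$$\mathsf A_0(\xi,\xi')\big(\nabla\phi(\xi)-\nabla\phi(\xi')\big)=0$$

in distributions off the diagonal. Integrating against a nonnegative bump $\omega(\xi')$ and inverting the resulting matrix shows that $\phi$ is smooth in $V$.

It follows that $\nabla\phi(\xi)-\nabla\phi(\xi')$ is a scalar multiple of $v-v'$. Summing around a nondegenerate triangle of velocities shows that its three scalars agree. So the scalar is a constant $c_1$, and $\nabla\phi-c_1v$ is constant. Since $v=\nabla\xi^0$, we conclude that $\phi\in\mathcal I$.

*Step 5: compactness and duality.* We have $\operatorname{dist}_{L^\infty}(\phi,\mathcal I)\le C\mathcal N(\phi)$. Otherwise there would be $\phi_n$ with $\|\phi_n\|_\infty=\operatorname{dist}_{L^\infty}(\phi_n,\mathcal I)=1$ and $\mathcal N(\phi_n)\to0$. By (12), a subsequence would converge uniformly, and its limit would contradict Step 4. Together with (12), this proves (9).

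Every continuous functional on $(L^1(V),|\cdot|_{-\alpha})$ is given by some $\phi\in L^\infty$. Testing on differences of approximate Dirac masses shows that $\phi\in C^{0,\alpha}(\overline V)$.

If the proposition failed, the Hahn–Banach theorem would separate $-h$ from the closed convex hull of

$$C_*|h|_{-\alpha}\,\{\mathcal Q(G):G\ge0,\ [G]\le1\}.$$

This would give $\phi$ with $\langle-h,\phi\rangle>C_*|h|_{-\alpha}\mathcal N(\phi)$. Since $h$ annihilates $\mathcal I$, that contradicts (9). ∎

## 4. Adding one collision term

Fix $\eta>0$ and $\alpha$ with

$$
\eta<\tfrac1{100},\qquad 3\eta<\tfrac94-2p,\qquad 12\eta<\tfrac3q-2,\qquad \alpha=1-\tfrac\eta{200}. \tag{13}
$$

**Proposition 6.** *Let $(f,F)$ be a subsolution with defect $Q$. Let $G\ge0$ be a profile, $0\le\theta\in C_c^\infty(\Omega^\circ)$, and $\delta>0$. There is a subsolution $(f',F')$ within distance $\delta$ of $(f,F)$, equal to it for $z\notin\Omega$, whose defect $Q'$ satisfies*

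$$
\|Q'-Q-\theta\,\mathcal Q(G)\|_{-\alpha}\le\delta .
$$

*Moreover,*

$$\|F'f'-Ff\|_{L^1}\le C_V[G]^2\int\theta\,dz+\delta .$$

The proof occupies this section. We may assume $\theta\not\equiv0$. For small $\varepsilon>0$ set

$$
a=\varepsilon^\eta,\qquad m=a\varepsilon,\qquad N=\frac1{am},\qquad \tau=\varepsilon^{1/4}a^{-2},\qquad L=\log\frac1\varepsilon,\qquad r=\varepsilon+|z|.
$$

A block will have focal size $\varepsilon$, mass of order $m$ and lifetime of order $\tau$. The number of blocks is $n=N\int\theta$, and we let $\varepsilon\to0$ through values for which $n$ is an integer. We will use

$$
Nm=a^{-1},\qquad N\varepsilon=a^{-2},\qquad N\tau^4=a^{-10},\qquad \tau\le a^2,\qquad \varepsilon/\tau\le a^2 .
$$

We write $X\lessapprox Y$ for $X\le CL^CY$. Constants $C$ may depend on all the fixed objects, but not on $\varepsilon$.

### 4.1 One block

Let $V_0\subset V$ be a compact set containing the supports of all $\psi_\mu$ and $\psi_{\mu\nu}$. Choose a profile $\Gamma\ge0$ equal to $1$ on $\operatorname{supp}G\cup(\{|y|\le4\}\times V_0)$. Define two solutions of the free equation:

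$$
b=m\varepsilon^{-3}G\Big(\frac{x-vt}\varepsilon,\xi\Big),\qquad
\gamma=\sqrt a\,m\sum_{\sigma}\sigma^{-3}\,\Gamma\Big(\frac{x-vt}\sigma,\xi\Big).
$$

The sum runs over $\sigma\in\{\varepsilon,2\varepsilon,4\varepsilon,\dots\}$ with $\sigma\le\tau$.

The function $\gamma$ is the positive solution that will dominate the correctors. Keeping only the largest $\sigma\le\max(\varepsilon,|z|)$ gives

$$
\gamma\ge\sqrt a\,m\,r^{-3}\qquad\text{for }|z|\le\tau,\ \xi\in V_0. \tag{14}
$$

Let $c$ solve $Dc=-\operatorname{div}_\xi(K_{F[b]}b)$ with $c|_{t=0}=0$. It plays the role of the temporal corrector in [3]. Explicitly, $c=am\varepsilon^{-3}H(t/\varepsilon,(x-vt)/\varepsilon,\xi)$, where

$$
H(s,y,\xi)=-\int_0^sK_{F[g]}(s',y+vs',\xi)\cdot\big(\nabla_\xi G-s'(\nabla_\xi v)\nabla_yG\big)(y,\xi)\,ds' .
$$

By (7), the derivatives $\partial_{s'}^k\nabla^l_{y,\xi}$ of the integrand are $O(\langle s'\rangle^{-1-k})$. Hence $H/L$, cut off smoothly at $|s|\sim\tau/\varepsilon$, satisfies the hypotheses of Lemma 4. Also, $H$ vanishes for $(y,\xi)\notin\operatorname{supp}G$. Since $aL\ll\sqrt a$, we have $|c|\le\gamma/2$ for $|t|\le2\tau$.

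Fix a cutoff $0\le\chi\le1$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Put

$$
u^+=\chi(t/\tau)(b+\gamma+c)\ \ge\ \tfrac12\chi(t/\tau)\gamma,\qquad S=\chi(t/\tau)K_{F[b]}b .
$$

The function $\partial_\mu J^\mu[u^+]=\tau^{-1}\chi'(t/\tau)J^0[b+\gamma+c]$ has integral zero and is supported in $|z|\le C\tau$. By Lemma 4, its derivatives of order $l$ are $\lessapprox m\tau^{-4-l}$. The usual compactly supported antidivergence on a cube, rescaled by $\tau$, gives a smooth $Y$ supported in $|z|\le C\tau$ with

$$
\partial_\mu Y^\mu=\partial_\mu J^\mu[u^+],\qquad|\partial^lY|\lessapprox m\tau^{-3-l}.
$$

The block is $u=u^+-Y\psi$. It satisfies

$$
\partial_\mu J^\mu[u]=0,\qquad Du=e-\operatorname{div}_\xi S,\qquad e=\tau^{-1}\chi'(t/\tau)(b+\gamma+c)-D(Y\psi). \tag{15}
$$

The functions $u,e,S$ are supported in $|z|\le C\tau$. Lemma 4 and (7) give

$$
\int|u|\,d\xi\lessapprox\frac m{r^3},\qquad |\partial J[u]|\lessapprox\frac m{r^4},\qquad \int|e|\,d\xi\lessapprox\frac m{\tau^4},\qquad\int|S|\,d\xi\le\frac{Cm^2}{r^5}. \tag{16}
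$$

To estimate the field, write $J[u]=J[b]+J[\gamma]+J[\chi c]+J_*$ with $J_*=(\chi-1)J[b+\gamma]-Y$. We have

$$|\partial J[\chi c]|\lessapprox am\,r^{-4},\qquad|\partial J_*|\lessapprox m(\tau+|z|)^{-4}.$$

Apply (7), rescaled, to the first two currents, and Lemma 3 to the last two. This gives

$$
|F[b]|\le\frac{Cm}{r^2},\qquad |F[u]-F[b]|\lessapprox\frac{\sqrt a\,m}{r^2}+\frac{am}{r(\varepsilon+d(z))}+\frac m{(\tau+|z|)(\tau+d(z))}. \tag{17}
$$

Integrating in polar coordinates in $x$,

$$
N\int_{|t|\le T}|F[u]|^2dz\lessapprox N\Big(m^2+\frac{a^2m^2}\varepsilon+\frac{m^2}\tau\Big)\le Ca^2. \tag{18}
$$

The last two terms in (17) are at most $a^2/r$ and $m/\tau^2$. Also,

$$\int|u-b|\,d\xi\lessapprox\sqrt a\,mr^{-3}+m(\tau+|z|)^{-3}.$$

Writing $F[u]u-F[b]b=(F[u]-F[b])u+F[b](u-b)$, we obtain

$$
N\|F[u]u-F[b]b\|_{L^1}+N\|S-K_{F[b]}b\|_{L^1}\lessapprox N\Big(\frac{\sqrt a\,m^2}\varepsilon+a^2m+\frac{m^2}\tau\Big)\le C\sqrt a . \tag{19}
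$$

By scaling, $N\int K_{F[b]}b\,dz=\bar S$ and $N\|F[b]b\|_{L^1}=\|F[g]g\|_{L^1}$. Use (8), (19), the smoothness of $\theta$ and the support of $S$. With $*$ denoting convolution in $z$, we get

$$
\|N\theta*S-\theta\bar S\|_{L^1}\lessapprox\sqrt a,\qquad N\|F[u]u\|_{L^1}\le C_V[G]^2+o(1). \tag{20}
$$

### 4.2 Random superposition

Let $z_1,\dots,z_n$ be independent points with density $\theta/\int\theta$. For a function $h$ of $z$, and possibly of $\xi$, write

$$
h_i=h(\cdot-z_i),\qquad h^\sharp=\sum_ih_i-N\theta*h=\sum_i(h_i-\mathbb Eh_i).
$$

Define

$$
w=u^\sharp,\qquad w^+=\sum_iu_i^+,\qquad F_i=F[u_i],\qquad F_w=F[w],\qquad W=m\sum_ir_i^{-3}\mathbf 1_{|z-z_i|\le\tau}.
$$

Fix a compact neighbourhood of $\operatorname{supp}\theta$ in $\Omega^\circ$. Let $\mathcal J$ be its causal future up to time $T$, which is a compact subset of $\Omega$. From now on we work in $0\le t\le T$. For small $\varepsilon$, all perturbations are supported in $z\in\mathcal J$, and $w^+(T)=0$.

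**Lemma 7.** *For small $\varepsilon$, the points can be chosen so that*

$$
\|F_w\|_{L^2}\lessapprox a,\quad \|e^\sharp\|_{L^2_zH^{-2}_\xi}\lessapprox a^4,\quad \Big\|F_ww-\sum_iF_iu_i\Big\|_{L^1}\lessapprox\tau,\quad\int|F_w|W\,dz\lessapprox1, \tag{21}
$$

*and so that every cylinder $\mathcal C=\{|t-t'|\le s,\ |x-x'-v'(t-t')|\le\sigma\}$ with $s,\sigma\ge\varepsilon$ and $|v'|\le1$ satisfies*

$$
\#\{i:z_i\in\mathcal C\}\le C(Ns\sigma^3+L). \tag{22}
$$

*Proof.* For Hilbert-space-valued $h$, independence gives

$$\mathbb E|h^\sharp(z)|^2\le n\,\mathbb E|h_1(z)|^2\le CN\int_{|t|\le T}|h|^2.$$

By (18), $\mathbb E|F_w(z)|^2\lessapprox a^2$. By (16) and the embedding $L^1\subset H^{-2}(\mathbb R^3)$,

$$\mathbb E\|e^\sharp(z)\|_{H^{-2}}^2\lessapprox Nm^2\tau^{-4}=a^8.$$

The field $F_w-F_i=\sum_{l\ne i}(F_l-\mathbb EF_l)-\mathbb EF_i$ is independent of $z_i$. Its second moment at each point is also at most $n\,\mathbb E|F_1|^2\lessapprox a^2$. Therefore

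$$
\mathbb E\sum_i\int|F_w-F_i|\,m r_i^{-3}\mathbf 1_{|z-z_i|\le C\tau}\,dz\lessapprox Nam\tau=\tau. \tag{23}
$$

Now

$$F_ww-\sum_iF_iu_i=\sum_i(F_w-F_i)u_i-F_w\,(N\theta*u),\qquad \int|N\theta*u|\,d\xi\lessapprox\tau/a.$$

This proves the third bound of (21) in expectation. The fourth follows in expectation from (23) and from $N\int_{|z|\le\tau}|F[u]|\,mr^{-3}dz\lessapprox1$, which is a consequence of (17). By Markov's inequality, (21) holds with probability at least $1/2$ after enlarging the constants.

The number $n_{\mathcal C}$ of points in a fixed cylinder is binomial, with mean at most $CNs\sigma^3$. Since $\mathbb E\exp n_{\mathcal C}\le\exp(2\mathbb En_{\mathcal C})$,

$$\mathbb P(n_{\mathcal C}>2\mathbb En_{\mathcal C}+9L)\le\varepsilon^9.$$

Each set $\mathcal C\cap\operatorname{supp}\theta$ lies in a cylinder whose sizes are bounded, dyadic and at most $Cs$ and $C\sigma$, and whose centre and velocity lie on bounded $\varepsilon$-grids. There are at most $C\varepsilon^{-8}$ such cylinders. So (22) holds with probability tending to $1$. ∎

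Fix such points. By (22), a ball of radius $\sigma\ge\varepsilon$ contains at most $C(N\sigma^4+L)$ of them, and at most $CN\sigma^4$ if $\sigma\ge\tau$. A time slab of length $s\ge\varepsilon$ contains at most $CNs$ of them.

**Pointwise bounds.** The ball count, (14), (16) and $\sup_\xi\int|u|\,dz\lessapprox m\tau$ give

$$
w^+\ge\tfrac12\sqrt a\,W\mathbf 1_{V_0},\qquad|w-w^+|\lessapprox\frac\tau a,\qquad\int w^+d\xi\lessapprox W+\frac\tau a,\qquad\int|e^\sharp|\,d\xi\lessapprox\frac1a. \tag{24}
$$

**Lebesgue norms.** For $1\le s<3/2$, we have $\|r^{-3}\mathbf 1_{|z|\le\tau}\|_{L^s_x}\lessapprox(\varepsilon+|t|)^{3/s-3}$. Summing over dyadic time slabs gives

$$
\sup_t\|W(t)\|_{L^s}\lessapprox a^{-1}\tau^{3/s-2}. \tag{25}
$$

In particular, $\sup_t(\|w^+(t)\|_{L^1}+\|w(t)\|_{L^1})\lessapprox\tau/a\le a$. Applying (22) with $v'=v$ and $s=2\tau$ gives

$$w^+\le Cm\sum_\sigma\sigma^{-3}(N\tau\sigma^3+L)\lessapprox\varepsilon^{-2}.$$

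Hence, by (13),

$$
\sup_t\|w^+\|_{L^p}^p\lessapprox a^{-3}\varepsilon^{9/4-2p}\to0,\qquad\sup_t\|w^+\|_{L^q_xL^1_\xi}\lessapprox a^{-3}\varepsilon^{(3/q-2)/4}\to0. \tag{26}
$$

**The potential.** We claim that $A_w=\Box^{-1}J[w]$ satisfies

$$
\|A_w\|_\infty\lessapprox a. \tag{27}
$$

By (24) and Lemma 3,

$$|A_w|\lessapprox\tau/a+m\sum_ir_i^{-1}\mathbf 1_{d(z-z_i)\le2\tau}.$$

The points with $r_i\le\tau$ contribute at most $Cm\sum_{\sigma\le\tau}\sigma^{-1}(N\sigma^4+L)\lessapprox a$. For $\sigma\ge\tau$, the points with $r_i\sim\sigma$ and $d(z-z_i)\le2\tau$ lie in $C(\sigma/\tau)^3$ balls of radius $\tau$. They contribute at most $CmN\sigma^2\tau\le C\tau/a$. Summing over dyadic $\sigma$ proves (27).

**The error.** By (15), $F'=F+F_w$ solves Maxwell's equations with current $J[f+w]$. The defect of $(f+w,F')$ is $Q+\theta\mathcal Q(G)+R$, where

$$
R=e^\sharp+\operatorname{div}_\xi\Big[(N\theta*S-\theta\bar S)+K_{F_w}f+K_Fw+\Big(K_{F_w}w-\sum_iS_i\Big)\Big].
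$$

The bracket is $\lessapprox\sqrt a$ in $L^1$, by (19)–(21) and $\|w\|_{L^1}\lessapprox a$. The second inequality of (5) with $s=a^2$, together with (21) and (24), gives $\|e^\sharp\|_{-1}\lessapprox a$. Thus

$$
\|R\|_{-1}\lessapprox\sqrt a,\qquad\int R\,d\xi=0. \tag{28}
$$

We also need crude bounds. Since $n\le C\varepsilon^{-2}$ and $\|u\|_{C^l}\le C\varepsilon^{-3-l}$,

$$
\|w\|_{C^l}\le C\varepsilon^{-5-l},\qquad\|F_w\|_{C^l}\le C\varepsilon^{-6-l},\qquad\|R\|_{C^1}\le C\varepsilon^{-13}. \tag{29}
$$

### 4.3 Restoring energy and momentum

Put $P^\nu=\int\xi^\nu R\,d\xi$. By (28), $\|P\|_{L^1}\lessapprox\sqrt a$. We solve $\partial_\mu M^{\mu\nu}=P^\nu$ with $M$ symmetric, using a cone-supported kernel as in Mao and Tao [15].

Let $\varpi\in C^\infty(S^3)$ have integral $1$ and support in $\{|x|<t\}$. Put $\mathsf k^\mu=z^\mu|z|^{-4}\varpi(z/|z|)$. Then $\partial_\mu\mathsf k^\mu=\delta_0$ and $\partial_\mu(z^\nu\mathsf k^\mu)=\mathsf k^\nu$. Therefore

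$$
M^{\mu\nu}=\mathsf k^\mu*P^\nu+\mathsf k^\nu*P^\mu-\partial_\kappa(z^\nu\mathsf k^\mu)*P^\kappa
$$

is symmetric and satisfies $\partial_\mu M^{\mu\nu}=P^\nu$.

Write this as $M=\mathcal K*P$. The kernel $\mathcal K$ is homogeneous of degree $-3$, smooth away from $0$, and supported in the future cone. So $M$ uses only earlier values of $P$, is smooth up to $t=T$, and is supported in $\mathcal J$.

**Lemma 8.** *We have $|M|\lessapprox aW+a^{1/8}$, $\|\partial M\|_{L^1}\lessapprox\sqrt a$ and $\|M\|_{C^1}\le C\varepsilon^{-13}$.*

*Proof.* The last bound follows from (29). Put $\ell=a^{1/8}$. With smooth radial cutoffs, split $\mathcal K=\mathcal K_0+\mathcal K_1+\mathcal K_2$, with supports in $|z|\le2\varepsilon^{20}$, $\varepsilon^{20}\le|z|\le2\ell$ and $|z|\ge\ell$ respectively.

By (29), $\|\mathcal K_0*P\|_{C^1}\le C\varepsilon^7$. On bounded sets, $\|\partial(\mathcal K_1+\mathcal K_2)\|_{L^1}\le CL$. These two facts give the bound on $\partial M$. Also,

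$$|\mathcal K_2*P|\le C\ell^{-3}\|P\|_{L^1}\lessapprox a^{1/8}.$$

It remains to bound $\mathcal K_1*P$. Since $\mathcal Q(G)$ annihilates $\mathcal I$,

$$
P^\nu=P_e^\nu+\int\nabla_\xi\xi^\nu\cdot S^\sharp\,d\xi-(F\diamond J[w])^\nu-(F_w\diamond J[f+w])^\nu,\qquad P^\nu_e=\int\xi^\nu e^\sharp\,d\xi .
$$

By (21) and (24), $\|P_e\|_{L^2}\lessapprox a^4$ and $\|P_e\|_\infty\lessapprox a^{-1}$. Hence $\|P_e\|_{L^5}\lessapprox a$. Since $|z|^{-3}\in L^{5/4}_{\rm loc}(\mathbb R^4)$, we get $|\mathcal K_1*P_e|\lessapprox a$.

The term $F_w\diamond J$ is a linear combination of products $(\partial A_w)J=\partial(A_wJ)-A_w\partial J$. Use (16), (24) and (27), together with $m/r\le a$ and $\tau\le a$. We obtain $P-P_e=P_1+\partial_\mu P_2^\mu$, where

$$
|P_1|\lessapprox1+am\sum_ir_i^{-4}\mathbf 1_{|z-z_i|\le C\tau},\qquad|P_2|\lessapprox a(1+W).
$$

We have $\|\mathcal K_1\|_{L^1}\le C\ell$, $\|\partial\mathcal K_1\|_{L^1}\le CL$, and

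$$
|\mathcal K_1|*\big(r^{-4}\mathbf 1_{|z|\le C\tau}\big)+|\partial\mathcal K_1|*\big(r^{-3}\mathbf 1_{|z|\le\tau}\big)\le CL\,r^{-3}\mathbf 1_{|z|\le3\ell}.
$$

To check the first convolution, split the integration variable $z'$ according to whether $|z-z'|\le r(z)/2$. The two regions contribute $Cr^{-3}$ and $CLr^{-3}$. For the second, split according to whether $r(z')\le r(z)/2$. The contributions are again $Cr^{-3}$ and $CLr^{-3}$.

Consequently,

$$
|\mathcal K_1*P|\lessapprox a+\ell+am\sum_{|z-z_i|\le3\ell}r_i^{-3}.
$$

The terms with $|z-z_i|\le\tau$ give $aW$. By the ball count, the others give at most $CamN\ell=C\ell$. ∎

### 4.4 Proof of Proposition 6

Define

$$
f'=f+w-M\psi,\qquad F'=F+F_w .
$$

**Equations.** By (4), $M\psi$ carries no current, so Maxwell's equations hold. The new defect satisfies

$$
R':=Q'-Q-\theta\mathcal Q(G)=R-D(M\psi)-\operatorname{div}_\xi(K_{F'}M\psi).
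$$

By (3), (4), (28) and $\partial_\mu M^{\mu\nu}=P^\nu$, the five moments of $R'$ vanish. So do those of $Q'$.

**Positivity.** The difference $f'-f$ is supported in $\mathcal J\times V_1$, for a compact set $V_1\subset V$ independent of $\varepsilon$. On this set $f$ has a positive minimum. Since $aL^C\ll\sqrt a$, Lemma 8 and (24) give the pointwise domination

$$|M\psi|\le w^++o(1).$$

Therefore, uniformly,

$$
f'\ge f-o(1),\qquad|f'-f|\le2w^++o(1). \tag{30}
$$

Thus $(f',F')$ is a subsolution for small $\varepsilon$.

**Distance.** By (26), (30) and $w^+(T)=0$, the three terms of the distance that involve $f'-f$ tend to zero. Both subsolutions conserve energy and have the same initial datum, so

$$
\tfrac12\|F_w(t)\|_{L^2}^2=-\langle F(t),F_w(t)\rangle-\iint\xi^0(f'-f)(t)\,dx\,d\xi .
$$

Maxwell's equations give $\frac d{dt}\langle F,F_w\rangle=-\int(j[f]\cdot E_w+j[w]\cdot E)\,dx$. Hence

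$$|\langle F(t),F_w(t)\rangle|\le C(\|F_w\|_{L^1}+\|w\|_{L^1})\lessapprox a.$$

It follows that $\sup_t\|F_w(t)\|_{L^2}\to0$.

**Defect.** By Lemma 8, (21) and (25), $\int|F'||M|\,dz\lessapprox a^{1/8}$. With (28) and the bound on $\partial M$, this gives $\|R'\|_{-1}\lessapprox a^{1/8}$. By (29) and Lemma 8, $\|R'\|_{L^1}\le C\varepsilon^{-19}$. The first inequality of (5) with $s=\varepsilon^{20}$ now yields

$$
\|R'\|_{-\alpha}\lessapprox\varepsilon^{20\alpha-19}+\varepsilon^{\eta/8-\eta/10}\to0 .
$$

**Force.** We have $F'f'-Ff=F_ww+F_wf+Fw-F'M\psi$. The last three terms tend to zero in $L^1$. By (20) and (21), the first has norm at most $C_V[G]^2\int\theta+o(1)$.

Taking $\varepsilon$ small completes the proof. ∎

## 5. Proofs of the theorems

### Proof of Theorem 2

Let $(f,F)$ be a subsolution with defect $Q$, and let $\delta>0$. The map $z\mapsto Q(z,\cdot)\in L^1(V)$ is continuous. So $Q$ can be approximated in $\|\cdot\|_{-\alpha}$ by finite sums $\sum_k\vartheta_k(z)Q(z^{(k)},\xi)$, where the functions $0\le\vartheta_k\in C_c^\infty(\Omega^\circ)$ have disjoint supports.

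Apply Proposition 5 to each $Q(z^{(k)},\cdot)$. We obtain finitely many $0\le\theta_l\in C_c^\infty(\Omega^\circ)$ and profiles $G_l\ge0$ with $[G_l]\le1$ such that

$$
\Big\|Q+\sum\theta_l\mathcal Q(G_l)\Big\|_{-\alpha}\le\delta,\qquad\sum\int\theta_l\le C_*\|Q\|_{-\alpha}+\delta .
$$

Now apply Proposition 6 once for each $l$, with sufficiently small tolerances.

Start from the given subsolution $(f_0,F_0)$ and repeat this procedure with decreasing tolerances. We obtain subsolutions $(f_k,F_k)$, all equal for $z\notin\Omega$, such that the distance between the $k$-th and the next is at most $2^{-k-1}\delta$, and

$$
\|Q_{k+1}\|_{-\alpha}\le2^{-k},\qquad\|F_{k+1}f_{k+1}-F_kf_k\|_{L^1}\le C_VC_*\|Q_k\|_{-\alpha}+2^{-k}.
$$

The constants $C_V$ and $C_*$ do not depend on $k$.

The sequence converges to a pair $(f,F)$ within distance $\delta$ of $(f_0,F_0)$. The densities are nonnegative and have a common compact support. The products $F_kf_k$ are Cauchy in $L^1$, and almost everywhere convergence along a subsequence identifies their limit as $Ff$. Since $Q_k\to0$ in distributions, $(f,F)$ is a weak solution.

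Finally, $J[f_k]$, $\Sigma[f_k]$ and $\Theta[F_k]$ converge in $C([0,T];L^1)$. So (2) and the global conservation laws pass to the limit. ∎

### Proof of Theorem 1

By charge conservation there is $x_0$ with $\bar f(T,x_0,\cdot)\not\equiv0$. Let $U$ be a connected component of the set where this function is positive.

There is a ball $U_0\Subset U$ on which $\log\bar f(T,x_0,\cdot)$ is not a linear combination of the fourteen functions of Section 2. Otherwise, by their independence, the coefficients would be locally constant and hence constant on $U$. Then $\log\bar f(T,x_0,\cdot)$ would be bounded on $U$, whereas it tends to $-\infty$ at $\partial U$.

We can therefore choose $\phi_1\in C_c^\infty(U_0)$ with

$$
J[\phi_1]=0,\qquad\Sigma[\phi_1]=0,\qquad\int\phi_1\log\bar f(T,x_0,\xi)\,d\xi>0 .
$$

Let $V$ be an open ball containing the momentum support of $\bar f$. Take a smooth function that is positive on $V$ and zero elsewhere. Modify it inside $U_0$ to obtain $\phi_2$ with $J[\phi_2]=0$ and $\Sigma[\phi_2]=0$.

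Let $\Omega=\{|x-x_0|<t-t_0,\ t\le T\}$. Choose $t_0\in(0,T)$ so close to $T$ that:

* $\operatorname{diam}\Omega<\delta$;
* $\bar f$ has a positive lower bound on $\overline\Omega\times U_0$;
* $\int\phi_1\log\bar f(T,x,\xi)\,d\xi>0$ whenever $(T,x)\in\Omega$.

Put $\zeta=\exp\big(-1/((t-t_0)^2-|x-x_0|^2)\big)$ on $\Omega$ and $\zeta=0$ elsewhere. This function is smooth for $t\le T$. For small $|s|$ and small $s'>0$, the pair

$$
f_*=\bar f+\zeta(z)\big(s\phi_1(\xi)+s'\phi_2(\xi)\big),\qquad F_*=\bar F
$$

is a subsolution. Indeed, $f_*>0$ on $\Omega\times V$ and its fourteen moments are those of $\bar f$, so (3) applies.

At $s=s'=0$,

$$
\partial_s\mathcal H(f_*(T))=\iint\zeta(T,x)\,\phi_1\log\bar f(T)\,dx\,d\xi>0 .
$$

Fix a small $s\neq0$. Then take $s'$ small, and apply Theorem 2 with a small tolerance. The functional $\mathcal H$ is continuous under uniform convergence of bounded nonnegative functions with a common compact support. We thus obtain a weak solution for which $\mathcal H(f(T))-\mathcal H(\bar f(0))$ has the sign of $s$ and size comparable to $|s|$. Letting $s\to0$ from either side gives infinitely many solutions of each kind. Properties 1–3 follow from Theorem 2.

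If $f$ were renormalized, then $\iint\beta(f(t))$ would be constant for every bounded $\beta\in C^1$ with $\beta(0)=0$. The bounded functions $f(0)$ and $f(T)$ would be equimeasurable and would have the same entropy. This proves property 4.

Finally, $f(T)$ is bounded with compact support, and $F(T)\in L^2$ satisfies the constraints. Theorem A continues the solution beyond $T$. ∎

## 6. Why smooth data require leaving the DiPerna–Lions class

For completeness we give a standard relative energy argument.

**Proposition 9.** *Let $(\bar f,\bar F)$ be a classical solution on $[0,T]$. Let $(f,F)$ be a distributional solution with the same datum, weakly continuous in $L^2$, with $f\ge0$. Suppose that its charge is constant, and that its energy and $\|f(t)\|_{L^2}$ are at most their initial values. Then $(f,F)=(\bar f,\bar F)$.*

*Proof.* Test the equation for $f$ with $\bar f$ and use the $L^2$ bound. This gives

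$$
\tfrac12\|(f-\bar f)(t)\|_{L^2}^2\le-\int_0^t\!\!\iint(f-\bar f)\,K_{F-\bar F}\cdot\nabla_\xi\bar f .
$$

Let $\Psi$ be smooth and convex, with $\Psi(s)=\max(s,0)$ for $|s|\ge1$. Put $\lambda(t)=\lambda_0+t\|\bar E\|_\infty$ and $\omega=\Psi(\xi^0-\lambda(t))$, where $\lambda_0$ is so large that $\omega=0$ near $\operatorname{supp}\bar f$. Then $\omega\ge0$ and $\partial_t\omega+\bar E\cdot\nabla_\xi\omega\le0$. The function $\varphi=\xi^0-\lambda(t)-\omega$ is radial and compactly supported in $\xi$.

Test the Vlasov equation with $\varphi$ and Maxwell's equations with $\bar F$. Both tests are justified by spatial cutoffs. With charge conservation and the energy inequality, they give

$$
\tfrac12\|(F-\bar F)(t)\|^2_{L^2}+\iint\omega f(t)\le\int_0^t\!\!\iint\Big[(\partial_t\omega+\bar E\cdot\nabla_\xi\omega)f-(E-\bar E)\cdot\nabla_\xi\varphi\,(f-\bar f)\Big].
$$

Both right-hand sides are at most $C\int_0^t\|f-\bar f\|_{L^2}\|F-\bar F\|_{L^2}$. Gronwall's lemma concludes the proof. ∎
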